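\documentclass{article}
\usepackage{amssymb,amsmath,amsthm}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}

\newcommand{\norm}[1]{\Vert#1\Vert}
\newcommand{\Real}{\mathbb R}
\newcommand{\V}{\mathcal V}
\newcommand{\Haus}{\mathcal H^{d-1}}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\diam}{diam}

\begin{document}
\title{Non-uniqueness for the Euler equations in bounded domains: arbitrary vortex sheets and generic data}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We study the incompressible Euler equations in a bounded domain of $\Real^d$, $d\geq2$, for initial data of finite energy. We prove that infinitely many admissible weak solutions exist whenever the initial velocity, extended by zero, jumps on a set of positive $(d-1)$-dimensional measure. No symmetry and no further regularity is assumed. We also prove that non-uniqueness holds on an open and dense set of data in $L^2$, and that every datum has a global admissible weak solution. As a consequence, a classical solution is unique among admissible weak solutions if and only if it vanishes on the boundary.
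\end{abstract}

\section{Introduction}

A weak solution of the Euler equations is called admissible if its kinetic energy never exceeds the initial one. Without boundaries this condition forces the solution to agree with the classical one while the latter exists \cite{lions,euler2}. It does not give uniqueness for rough data. The convex integration method of De Lellis and Sz\'ekelyhidi \cite{euler1,euler2} produces ``wild'' data, from which infinitely many admissible solutions emanate, and such data are dense in $L^2$ \cite{young}.

It is harder to decide whether a given datum is wild. Sz\'ekelyhidi \cite{vortex} showed this for the flat vortex sheet. Bardos, Sz\'ekelyhidi and Wiedemann \cite{BSW} treated a circular sheet in a planar annulus, and deduced that weak-strong uniqueness can fail in the presence of a wall. Vasseur and Yang \cite{VY} gave a further example, the constant flow in a channel. Mengual and Sz\'ekelyhidi \cite{MS} removed the symmetry assumption for planar sheets whose curve and strength are sufficiently regular. On the torus, Cheskidov, Zeng and Zhang \cite{CZZ} found wild data just below Lipschitz regularity, under intermittency and roughness conditions. Uniqueness can be recovered by imposing conditions on the weak solution near the wall, see \cite{BSW,survey,EQ}.

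Two recent results concern general $L^2$ data. Demmel and Wiedemann \cite{DW} proved that on the torus every datum has an admissible weak solution, and they left the case of a domain with boundary open. Galeati \cite{galeati} proved that on $\mathbb T^2$ and $\Real^2$ the initial value problem is well-posed for a residual set of data.

In this paper we show that the non-uniqueness of \cite{BSW} requires nothing but a jump, in the interior or at the wall, in any dimension. We also settle the existence problem in bounded domains. Finally, we show that a wall reverses the generic picture: the data for which uniqueness holds form a nowhere dense set. Since the data are merely square integrable, we cannot write down a subsolution as in \cite{vortex,BSW,MS}. We obtain one instead by letting a small stress act on the fluid in feedback form, and proving that it extracts more energy than it costs.

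\section{Statement of the main results}

\subsection{Formulation of the equations}

Let $\Omega\subset\Real^d$, $d\geq2$, be a bounded Lipschitz domain with inner unit normal $\nu$. We consider
\begin{equation}\label{euler}
\partial_tv+\dv(v\otimes v)+\nabla p=0,\qquad \dv v=0,\qquad v\cdot\nu|_{\partial\Omega}=0,\qquad v|_{t=0}=v_0 .
\end{equation}
Let $\V$ be the space of divergence-free fields in $C_c^\infty(\Omega;\Real^d)$ and $H$ its closure in $L^2(\Omega)$. Equivalently, $H$ is the orthogonal complement of the gradients. We write $(\cdot,\cdot)$ and $\norm{\cdot}$ for the $L^2$ product and norm. Elements of $H$ are always extended by zero, and are then divergence-free in $\Real^d$.

Given $v_0\in H$ and $T\in(0,\infty]$, a \emph{weak solution} on $(0,T)$ is a bounded, weakly continuous map $v:[0,T)\to H$ such that
\[
(v(t),\phi)=(v_0,\phi)+\int_0^t\int_\Omega v\otimes v:\nabla\phi\,dx\,ds\qquad\text{for all }\phi\in\V,\ t<T.
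\]
It is \emph{admissible} if $\norm{v(t)}^2\leq E_0:=\norm{v_0}^2$ for all $t$. This is the notion used in \cite{BSW}. Statements about conservation or monotonicity of the energy are understood up to a null set of times. We call $v_0$ \emph{wild} if for every $T>0$ it has infinitely many admissible weak solutions on $(0,T)$.

\subsection{Wild data}

A point $x\in\overline\Omega$ is a \emph{jump point} of $v_0$ if there are vectors $v^+\neq v^-$ and a unit vector $\xi$ such that
\begin{equation}\label{jump}
\lim_{r\to0}r^{-d}\int_{|y|<r}|v_0(x+y)-V_x(y)|^2dy=0,\qquad
V_x(y)=\begin{cases}v^+&\text{if }y\cdot\xi>0,\\ v^-&\text{if }y\cdot\xi<0.\end{cases}
\end{equation}
Because of the extension by zero, a boundary point at which the fluid slips is a jump point.

\begin{thm}\label{t:jump}
Let $\partial\Omega$ be smooth and $v_0\in H$. If the set of jump points of $v_0$ has positive $\Haus$-measure, then $v_0$ is wild.
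\end{thm}

This covers the datum of \cite[Theorem 1]{BSW}. It covers any datum that has distinct one-sided limits along a piece of a $C^1$ hypersurface, or a non-zero limit along a piece of the wall, however rough it is elsewhere. The second criterion involves no local structure at all.

\begin{thm}\label{t:generic}
Let $\Omega$ be a bounded Lipschitz domain and $v_0\in H$. If
\begin{equation}\label{aniso}
\int_\Omega v_0\otimes v_0:\nabla^2P\,dx\neq0
\end{equation}
for some harmonic polynomial $P$, then $v_0$ is wild. In particular, $v_0$ is wild unless the matrix $\int_\Omega v_0\otimes v_0\,dx$ is a multiple of the identity. The wild data contain an open and dense subset of $H$.
\end{thm}

Both theorems rely on the following one, which answers the question left open in \cite[Section 1.4]{DW} for bounded domains.

\begin{thm}\label{t:exist}
Let $\Omega$ be a bounded Lipschitz domain. Every $v_0\in H$ has an admissible weak solution on $(0,\infty)$. Moreover, there is $T_*\in[0,\infty]$ with the following properties.
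\begin{itemize}
\item[(i)] On $(0,T_*)$ the admissible weak solution is unique and conserves energy.
\item[(ii)] For every $T>T_*$ there are infinitely many admissible weak solutions on $(0,T)$ which conserve energy, and infinitely many whose energy is strictly decreasing on $(T_*,T)$.
\end{itemize}
\end{thm}

Thus $v_0$ is wild exactly when $T_*=0$, and Theorems \ref{t:jump} and \ref{t:generic} yield both conservative and strictly dissipating solutions. For classical solutions the answer is complete.

\begin{cor}\label{c:ws}
Let $\partial\Omega$ be smooth and let $U\in C^1(\overline\Omega\times[0,T])$ solve \eqref{euler}. Then $U$ is the only admissible weak solution on $(0,T)$ with its initial data if and only if $U=0$ on $\partial\Omega\times[0,T]$. Otherwise there are infinitely many admissible weak solutions with these data that are not dissipative in the sense of Lions.
\end{cor}

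We do not obtain an explicit description of all wild data in $H$. Also, in contrast with the explicit constructions of \cite{BSW,MS}, we do not confine the turbulent region or bound the solutions near $t=0$, and we make no claim about the local energy inequality.

\section{Subsolutions and convex integration}\label{s:sub}

For a divergence-free $\phi\in C^1(\overline\Omega)$ let $S(\phi)=\frac12(\nabla\phi+\nabla\phi^t)$ and
\[
\Lambda(\phi)=\max\{-\xi\cdot S(\phi)(x)\xi:\ x\in\overline\Omega,\ |\xi|=1\}.
\]
Since $S(\phi)$ is traceless, $|S(\phi)|\leq C\Lambda(\phi)$. Moreover,
\begin{equation}\label{hardy}
|\phi(x)|\leq C\dist(x,\partial\Omega)\Lambda(\phi)\qquad\text{for }\phi\in\V.
\end{equation}
Indeed, for all $\xi$ in a cone of fixed aperture, the ray from $x$ in direction $\xi$ leaves $\Omega$ within distance $C\dist(x,\partial\Omega)$, and along it $\partial_\xi(\phi\cdot\xi)=\xi\cdot S(\phi)\xi$.

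The quadratic form
\[
A_\phi(v)=\int_\Omega v\otimes v:\nabla\phi\,dx+\Lambda(\phi)\norm v^2
\]
is non-negative, hence convex and weakly lower semicontinuous. The next definition is the energy-variational formulation of Eiter and Lasarzik \cite{EL}, without monotonicity of the energy.

\begin{defn}
A \emph{subsolution} is a pair $(v,E)$, where $v$ is a bounded, weakly continuous $H$-valued function of time and $E$ is locally integrable, such that
\begin{equation}\label{sub}
(v(t)-v(s),\phi)\geq\int_s^t\big(A_\phi(v)-\Lambda(\phi)E\big)\,d\tau\qquad\text{for all }s<t,\ \phi\in\V.
\end{equation}
\end{defn}

Using $\pm\phi$ one sees that $\norm v^2\leq E$ a.e., and that $v$ is a weak solution if and only if $(v,\norm v^2)$ is a subsolution. The function $E$ may be increased. Subsolutions may be concatenated in time, and countable convex combinations of uniformly bounded subsolutions are subsolutions. We need three more properties. Fix finite-dimensional spaces $\V_1\subset\V_2\subset\dots$ whose union is $C^1$-dense in $\V$.

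\emph{Compactness.} Let $v_N$ be uniformly bounded in $H$, $E_N\leq C$ and $\limsup E_N\leq E$ pointwise. Suppose that for each $\phi\in\bigcup\V_N$ the pairs $(v_N,E_N)$ satisfy \eqref{sub} up to an error which tends to zero uniformly. Then a subsequence converges weakly at every time to some $v$, and $(v,E)$ is a subsolution. This follows from the Arzel\`a--Ascoli theorem, lower semicontinuity and Fatou's lemma.

\emph{Existence.} Compactness applies to the Galerkin approximations of \eqref{euler} in $\V_N$. So every $u_0\in H$ is the initial value of a subsolution $(v,\norm{u_0}^2)$ on $[0,\infty)$. In particular, any subsolution can be \emph{restarted} at a time $t_0$ with $E=\norm{v(t_0)}^2$ for $t>t_0$.

\emph{Averaging in time.} Let $\pi$ be a probability measure and $\tau_\sigma(t)$ a family of $C^1$ functions with $\tau_\sigma(0)=0$, $\dot\tau_\sigma>0$ and $\int\dot\tau_\sigma^{-1}d\pi(\sigma)\leq1$. If $(v,E)$ satisfies \eqref{sub} for some $\phi$, then so does
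\begin{equation}\label{average}
\bar v(t)=\int v(\tau_\sigma(t))\,d\pi(\sigma),\qquad \bar E(t)=\int\dot\tau_\sigma(t)E(\tau_\sigma(t))\,d\pi(\sigma).
\end{equation}
To see this, change variables in \eqref{sub} and note that $A_\phi(\bar v)\leq\int\dot\tau_\sigma A_\phi(v(\tau_\sigma))\,d\pi$ by the Cauchy--Schwarz inequality.

Convex integration enters only through the following result. It is \cite[Theorem 6]{BSW} and \cite[Theorem 7]{notes}, and goes back to \cite[Proposition 2]{euler2}. In the notation used there, $2\bar e=|u|^2+\tr R$, and $\bar u$ is the traceless part of $u\otimes u+R$.

\begin{thm}[Subsolution criterion]\label{t:ci}
Let $u:[a,b]\to H$ be weakly continuous and let $R$ be a symmetric matrix field. Suppose that both are bounded on $\Omega\times(a,b)$ and that
\begin{equation}\label{ER}
\partial_tu+\dv(u\otimes u+R)+\nabla q=0.
\end{equation}
Suppose that $u,R,q$ are continuous and $R>0$ on a subdomain $\mathcal U$ of $\Omega\times(a,b)$, and that $R=0$ a.e.\ outside $\mathcal U$. Then there are infinitely many weak solutions $v$ with $v(a)=u(a)$, $v=u$ a.e.\ outside $\mathcal U$, and $|v|^2=|u|^2+\tr R$ a.e.
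\end{thm}

The obstacle pointed out in \cite{DW} is that the stress of a subsolution may be a measure concentrated on $\partial\Omega$, which cannot be mollified. We avoid it by smoothing only the velocity, and then finding a new stress by duality. For this we have to approximate test fields.

\begin{lem}\label{l:approx}
There are linear maps $J_j:H\to\V$, each bounded from $L^2$ to $C^1$, such that $J_j\phi\to\phi$ in $L^2$ for every $\phi\in H$. If in addition $S(\phi)\geq-cI$ in $\mathcal D'(\Real^d)$, then $\nabla J_j\phi\to\nabla\phi$ in $L^2$, $\Lambda(J_j\phi)\leq Cc$, and $\limsup_j\Lambda(J_j\phi)\leq c$.
\end{lem}

\begin{proof}
Take a finite smooth partition of unity $\zeta_i$ near $\overline\Omega$ such that each $\zeta_i$ is supported either in $\Omega$, in which case we set $e_i=0$, or in a chart where $\Omega$ is a Lipschitz epigraph in a direction $e_i$. Let $\phi_i$ be the mollification of $\phi$ at scale $1/j$, translated by $Le_i/j$. For a large fixed $L$ and all large $j$ we have $\psi=\sum\zeta_i\phi_i\in C_c^\infty(\Omega)$, and
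\[
\dv\psi=\sum\nabla\zeta_i\cdot(\phi_i-\phi),\qquad
S(\psi)=\sum\zeta_iS(\phi_i)+\operatorname{sym}\sum(\phi_i-\phi)\otimes\nabla\zeta_i .
\]
Bogovskii's operator $\mathcal B$ is a linear right inverse of the divergence on functions of mean zero. It preserves $C_c^\infty(\Omega)$ and is bounded from $W_0^{k,p}$ to $W_0^{k+1,p}$ for $k\geq0$ and $1<p<\infty$, see \cite{BS}. Set $J_j\phi=\psi-\mathcal B\dv\psi$. The first assertion follows.

If $S(\phi)\geq-cI$, then $|S(\phi)|\leq Cc$. By Korn's inequality, $\norm\phi_{W^{1,p}(\Real^d)}\leq Cc$ for a fixed $p>d$. Hence $\phi_i\to\phi$ in $W^{1,p}$ and uniformly, so that $\mathcal B\dv\psi\to0$ in $C^1$. Since $S(\phi_i)\geq-cI$, the remaining assertions follow.
\end{proof}

\begin{prop}\label{p:strict}
Let $(v,E_0-\gamma)$ be a subsolution on $[0,\infty)$, where $\gamma$ is continuous and strictly increasing with $\gamma(0)=0$. Let $e=E_0$ or $e=E_0-\gamma/2$. Then there are weak solutions on $(0,\infty)$ with initial value $v(0)$ and squared norm $e(t)$ for a.e.\ $t$, and infinitely many of them are distinct on any given interval $(0,T)$.
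\end{prop}

\begin{proof}
\emph{Step 1: the velocity.} As in \cite{DW}, we begin with a mollification whose scale depends on time. Choose $h\in C^1([0,\infty))$, smooth for $t>0$, with $h(0)=0$ and $0<E_0\dot h\leq\gamma/4$ for $t>0$. Apply \eqref{average} with $\tau_\sigma=t+\sigma h(t)$ and a density in $C_c^\infty(0,1)$. This gives a subsolution $(\bar v,E_0-\frac34\gamma)$ with $\bar v(0)=v(0)$ and $\bar v\in C^\infty((0,\infty);H)$.

Let $\eta=c_0\min\{\gamma,1\}$, with $c_0>0$ small. Projecting $\bar v$ onto the spaces $\V_N$ and using a locally finite partition of unity in time, we find a smooth $u$ on $\Omega\times(0,\infty)$, locally in time with values in some $\V_N$, such that
\[
\norm{u-\bar v}+\norm{\partial_t(u-\bar v)}\leq\eta .
\]
Put $F=\partial_tu+\dv(u\otimes u)$. By \eqref{sub} and \eqref{hardy}, for each $t>0$,
\begin{equation}\label{dual}
(F,\phi)\geq-m\Lambda(\phi)\quad\text{for all }\phi\in\V,\qquad m:=E_0-\tfrac34\gamma-\norm{\bar v}^2+C\eta>0.
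\end{equation}

\emph{Step 2: the stress.} Fix $t>0$. Let $\mathcal C\subset L^2(\Omega)$ be the convex set of all fields $-\dv R-\nabla q$, where $R,q\in C_c^\infty(\Real^d)$, $R$ is symmetric and non-negative, and $\int_{\Real^d}\tr R\leq m$. We claim that $F\in\overline{\mathcal C}$.

Otherwise there are $\phi\in L^2(\Omega)$ and $c\geq0$ with $(F,\phi)<-c\leq(f,\phi)$ for all $f\in\mathcal C$. Varying $q$ shows that $\phi\in H$. Varying $R$ shows that $S(\phi)\geq-(c/m)I$ in $\mathcal D'(\Real^d)$. Inserting $J_j\phi$ into \eqref{dual} gives $(F,\phi)\geq-c$, a contradiction.

By continuity and another partition of unity in time, we obtain smooth $R\geq0$ and $q$ on $\Real^d\times(0,\infty)$ such that $\int\tr R\,dx\leq m+\eta$, and such that $f=F+\dv R+\nabla q$ satisfies $\norm f_{L^2(\Omega)}<\eta$. Cut $f$ off smoothly outside $\overline\Omega$ so that $\norm f_{L^2(\Real^d)}\leq2\eta$. Let $\Sigma$ be the diagonal matrix with entries $-\int_{-\infty}^{x_i}f_i\,dx_i$. Then $\dv\Sigma=-f$ and $\norm\Sigma_{L^2(\Omega)}\leq C\eta$. If $c_0$ is small, there is a continuous function $c(t)>0$ such that
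\[
R'=R+\Sigma+(|\Sigma|+c(t))I\qquad\text{satisfies}\qquad \norm u^2+\int_\Omega\tr R'\,dx=e(t).
\]
The field $R'$ is continuous and positive definite on $\overline\Omega\times(0,\infty)$, and $(u,R')$ solves \eqref{ER} with a continuous pressure.

\emph{Step 3: the solutions.} Let $0<a<b$. Theorem \ref{t:ci} on $(b,b+1)$ gives a bounded weak solution starting from $u(b)$. Use it to continue $u|_{[a,b]}$, with zero stress, and apply the theorem again with $\mathcal U=\Omega\times(a,b)$. We get infinitely many weak solutions on $[a,b]$ with squared norm $e$ that agree with $u$ at both endpoints. Concatenate such solutions over the intervals $[2^j,2^{j+1}]$, $j\in\mathbb Z$. Since $u(t)\rightharpoonup v(0)$ as $t\to0$, the result has initial value $v(0)$.
\end{proof}

Restarting in order to discard an energy defect is a device used in \cite{FJL,DW}. On the torus, the link between non-uniqueness and subsolutions that lose energy is stated without proof in \cite[Section 1.3]{DW}.

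\begin{proof}[Proof of Theorem \ref{t:exist}]
Let $\mathcal A$ be the non-empty convex set of all $v$ such that $(v,E_0)$ is a subsolution on $[0,\infty)$ with $v(0)=v_0$. Define
\begin{equation}\label{Tstar}
T_*=\inf\{t:\ \norm{v(t)}^2<E_0\text{ for some }v\in\mathcal A\}.
\end{equation}
On $[0,T_*)$ every $v\in\mathcal A$ has squared norm $E_0$ and is therefore a weak solution. Any two of them coincide there, by strict convexity of the norm. Every admissible weak solution extends to an element of $\mathcal A$ by restarting. This proves (i), and also existence if $T_*=\infty$.

If $T_*<\infty$, choose $t_n\to T_*$ and $v_n\in\mathcal A$ with $a_n=E_0-\norm{v_n(t_n)}^2>0$. Restart $v_n$ at $t_n$. Then $v=\sum_{n\geq1}2^{-n}v_n$ is a subsolution with
\[
E(t)=E_0-\sum_{n:\,t_n<t}2^{-n}a_n .
\]
The sum is non-decreasing, and positive for $t>T_*$. It therefore dominates a continuous, strictly increasing function on $[T_*,\infty)$ that vanishes at $T_*$. Apply Proposition \ref{p:strict} from time $T_*$ on.
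\end{proof}

\section{Non-Uniqueness for Generic Initial Data}\label{s:generic}

For a smooth flow, the integral in \eqref{aniso} equals $-\int_{\partial\Omega}p\,\partial_\nu P$. If it is not zero, the pressure varies along the wall and keeps the adjacent fluid in motion. We extract energy from this motion by friction in a thin layer. The quadratic forms in \eqref{aniso} are familiar from the study of spatial decay in the whole space \cite{DS}, and the boundary corrector below is of Kato's type \cite{kato}.

\begin{proof}[Proof of Theorem \ref{t:generic}]
We may assume that the integral in \eqref{aniso} equals $1$. Let $\Gamma_\ell=\{x\in\Omega:\dist(x,\partial\Omega)<\ell\}$, so that $|\Gamma_\ell|\leq C\ell$. Write $\nabla P=\dv\mathsf A$ with a smooth skew-symmetric matrix field $\mathsf A$. Choose $\psi_\ell\in C_c^\infty(\Omega)$ with $\psi_\ell=1$ outside $\Gamma_\ell$ and $|\nabla^k\psi_\ell|\leq C\ell^{-k}$ for $k\leq2$. Then $\Phi_\ell=\dv(\psi_\ell\mathsf A)$ belongs to $\V$, equals $\nabla P$ outside $\Gamma_\ell$, and satisfies
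\[
|\Phi_\ell|\leq C\ell^{-1},\qquad|\nabla\Phi_\ell|\leq C\ell^{-2}.
\]
Set $\ell(t)=2^{-16j}$ on $I_j=(2^{-j},2^{1-j}]$, $j\geq1$. We may assume that each of the corresponding fields $\Phi_\ell$ lies in some $\V_N$.

\emph{Step 1: friction.} Let $w=w_N(t)\in\V_N$ start from the projection of $v_0$ and solve
\begin{equation}\label{friction}
(\partial_tw,\phi)=\int_\Omega w\otimes w:\nabla\phi\,dx-\ell^{-1/2}\int_{\Gamma_\ell}w\cdot\phi\,dx\qquad\text{for }\phi\in\V_N,
\end{equation}
where the last term is omitted for $t>1$. That term vanishes near $t=0$, since the fields in $\V_N$ have compact support. Put $b(t)=\norm w_{L^2(\Gamma_\ell)}$ for $t\leq1$ and $b(t)=0$ for $t>1$. Then
\[
\norm{w(t)}^2\leq E_0-D(t),\qquad D(t)=2\int_0^t\ell^{-1/2}b^2\,ds .
\]
By \eqref{hardy}, the friction term is at most $C\ell b\Lambda(\phi)$ in modulus. Hence $w$ satisfies \eqref{sub} for $\phi\in\V_N$ with
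\begin{equation}\label{cost}
E=E_0-D+C\ell b .
\end{equation}

\emph{Step 2: the dissipation.} For each $\phi\in\bigcup\V_N$ the functions $(w_N,\phi)$ are uniformly Lipschitz for large $N$. Also $\norm{w(t)-v_0}^2\leq2(v_0-w(t),v_0)$. So $w_N(t)$ is close to $v_0$ in $L^2$ for small $t$, uniformly in large $N$. In particular $\int w\otimes w:\nabla^2P\geq\frac12$ for such $t$ and $N$.

Fix a large $j$, and then let $N$ be large. Since $(w,\nabla P)=0$, we have $|(w,\Phi_\ell)|\leq C\ell^{-1/2}b$ on $I_j$. Test \eqref{friction} with $\zeta(t)\Phi_\ell$, where $\zeta\in C_c^\infty(I_j)$ satisfies $0\leq\zeta\leq1$, $\int\zeta\geq2^{-j-1}$ and $|\dot\zeta|\leq C2^j\leq C\ell^{-1/2}$. This gives
\[
2^{-j-2}\leq C\int_{I_j}\Big(\frac b\ell+\frac{b^2}{\ell^2}\Big)dt .
\]
By Young's inequality, $\int_{I_j}b^2\geq c\,2^{-j}\ell^2$, so $D(2^{1-j})\geq c\,2^{-25j}$. Consequently
\begin{equation}\label{gain}
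\liminf_{N\to\infty}D(t)\geq ct^{25}\qquad\text{for all small }t.
\end{equation}

\emph{Step 3: averaging.} The term $C\ell b$ in \eqref{cost} may exceed $D$ at individual times, so we average. For small $t$ we use \eqref{average} with
\[
d\pi=e^{-\sigma}d\sigma\ \text{ on }(0,\infty),\qquad h=t^{14},\qquad\tau_\sigma=t+(\sigma-1)h+4\int_0^t\dot h^2 .
\]
Write $\dot\tau_\sigma=1+y$. Then $y\geq-\frac12$, so $\dot\tau_\sigma^{-1}\leq1-y+2y^2$. Hence
\[
\int\dot\tau_\sigma^{-1}d\pi\leq1-2\dot h^2+32\dot h^4\leq1,
\]
as required. Also $t/2\leq\tau_\sigma\leq(2+\sigma)t$.

Fix $t$. By Young's inequality and $\ell(s)\leq s^{16}$, for all $s>0$,
\[
C\ell(s)b(s)\leq\tfrac12h(t)\dot D(s)+Cs^{40}/h(t).
\]
The weight $\omega(\sigma)=e^{-\sigma}\dot\tau_\sigma$ has integral $1+4\dot h^2$ and satisfies $-\omega'\leq\omega$. An integration by parts therefore gives
\[
\int_0^\infty\omega\,h\dot D(\tau_\sigma)\,d\sigma=\int_0^\infty\omega\,\partial_\sigma\big(D(\tau_\sigma)\big)\,d\sigma\leq\int_0^\infty\omega D(\tau_\sigma)\,d\sigma .
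\]
It follows that
\[
\bar E(t)\leq(1+4\dot h^2)E_0-\tfrac12D(t/2)+Ct^{26}\leq E_0-\tfrac12D(t/2)+Ct^{26}.
\]
By \eqref{gain} and compactness, there is a subsolution starting from $v_0$ with $E=E_0-ct^{25}$ on a short interval. After restarting it at the end of that interval, \eqref{Tstar} gives $T_*=0$.

Finally, quadratic $P$ correspond to traceless symmetric matrices, which gives the second assertion. The continuous quadratic form $\int(v_1^2-v_2^2)\,dx$ is not identically zero on $H$: take $v=(\partial_2\psi,-\partial_1\psi,0,\dots,0)$ with $\psi\in C_c^\infty(\Omega)$ oscillating rapidly in $x_2$. Its zero set is therefore closed and has empty interior.
\end{proof}

\section{Non-Uniqueness for Discontinuous Initial Data}\label{s:jump}

In this section $\partial\Omega$ is smooth and $v_0$ is as in Theorem \ref{t:jump}. The idea is as follows. Energy that has been removed from the flow can be spent on a stress, which we place where the compression is strongest. The removed energy $g$ then grows at the rate $2\Lambda g$. If $g$ stays below $\delta t$, this bounds $\Lambda$, and a blow-up argument shows that the bound is incompatible with a jump.

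\subsection{A controlled approximation}

Fix an integer $k>d/2+2$. Let $X=H\cap H^k(\Omega)$, with the $H^k$ product $(\cdot,\cdot)_k$. Fields in $X$ are tangent to $\partial\Omega$ but need not vanish there. Put $\beta(w)=w/(1+|w|)$.

\begin{lem}\label{l:control}
Let $\delta,g_0,\epsilon\in(0,1)$. There exist $w\in C([0,1];H)\cap L^2(0,1;X)$ with $\partial_tw\in L^2(0,1;X')$, an absolutely continuous function $g$, and non-negative symmetric matrix measures $R(t)$ on $\overline\Omega$ with $\tr R(t)(\overline\Omega)=g(t)$, such that $w(0)=v_0$, $g(0)=g_0$ and, for all $\phi\in X$,
\begin{gather}
\langle\partial_tw,\phi\rangle=\int_\Omega w\otimes w:\nabla\phi+\int_{\overline\Omega}\nabla\phi:dR-\sqrt\delta\int_{\partial\Omega}\beta(w)\cdot\phi-\epsilon(w,\phi)_k,\label{weq}\\
\dot g=2\Lambda(w)g+2\sqrt\delta\int_{\partial\Omega}\beta(w)\cdot w,\label{geq}\\
\norm{w(t)}^2+g(t)+2\epsilon\int_0^t\norm w_{H^k}^2\,ds\leq E_0+g_0.\label{energy}
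\end{gather}
\end{lem}

\begin{proof}
Take increasing finite-dimensional spaces $X_N$ with dense union in $X$. Solve \eqref{weq} in $X_N$ with
\[
R=g\,\frac{e^{-\kappa S(w)}\,dx}{\int_\Omega\tr e^{-\kappa S(w)}\,dx},
\]
together with \eqref{geq}, in which $\Lambda(w)$ is replaced by $\Lambda_\kappa(w)=-g^{-1}\int\nabla w:dR$. The quantity $\Lambda_\kappa(w)$ is the derivative in $\kappa$ of the convex function $\log\int\tr e^{-\kappa S(w)}$. It increases from $0$ to $\Lambda(w)$ as $\kappa$ goes from $0$ to $\infty$. By Dini's theorem we can choose $\kappa$ so that $\Lambda-\Lambda_\kappa\leq1/N$ on $\{w\in X_N:\norm w^2\leq E_0+1\}$.

This system of ordinary differential equations satisfies \eqref{energy}, as one sees by testing with $w$, and so it is globally solvable. By the Aubin--Lions argument a subsequence of $w_N$ converges in $L^2(0,1;C^1(\overline\Omega))$ and weakly at every time. We may also assume that $g_N$ converges uniformly and $R_N$ weakly-$*$. All terms pass to the limit. The bound on $\partial_tw$, and with it the continuity of $w$, follow from \eqref{weq}.
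\end{proof}

\begin{prop}\label{p:growth}
There are $\delta,t_*\in(0,1)$ with the following property. For every $g_0\in(0,1)$ and all sufficiently small $\epsilon$, the solutions of Lemma \ref{l:control} satisfy $g(t)\geq\delta t$ on $[0,t_*]$.
\end{prop}

\begin{proof}[Proof of Theorem \ref{t:jump}]
For $\phi\in\V$ the boundary term in \eqref{weq} vanishes, and $\int\nabla\phi:dR\geq-\Lambda(\phi)g$. By \eqref{energy}, the pair $(w,E_0+g_0)$ satisfies \eqref{sub} up to an error $C_\phi\sqrt\epsilon$. Let $g_0\to0$ and $\epsilon\to0$ in accordance with Proposition \ref{p:growth}. We obtain a subsolution $(v,E_0)$ starting from $v_0$ with $\norm{v(t)}^2\leq E_0-\delta t$ on $[0,t_*]$. Hence $T_*=0$.
\end{proof}

The rest of the section proves Proposition \ref{p:growth}. We assume that it is false.

\subsection{Blow-up at a jump point}

By countable subadditivity there are $A\geq1$ and a set $J$ of jump points with $\Haus(J)>0$ such that, for $x\in J$,
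\[
|v^+-v^-|\geq1/A,\qquad r^{-d}\int_{|y-x|<r}|v_0|^2\leq A\quad\text{for all }r>0,
\]
and such that either $J\subset\partial\Omega$ (the \emph{boundary case}) or $\dist(J,\partial\Omega)\geq1/A$ (the \emph{interior case}). For each $n\geq2$ there are $r_n\in(0,1)$ and a set $J^n\subset J$ of positive Hausdorff content $\Haus_\infty(J^n)$ on which the expression under the limit in \eqref{jump} is at most $1/n$ for all $r\leq r_n$.

Take $t_*=r_n/n$ and $\delta\leq n^{-4}$, with $\delta^{1/4}$ much smaller than $\Haus_\infty(J^n)$. By assumption there is $g_0$ for which the conclusion of the proposition fails for arbitrarily small $\epsilon$. We fix such an $\epsilon$, whose smallness in terms of $n$ and $g_0/\delta$ is specified in the proof of Lemma \ref{l:local}. Let $T\in[g_0/\delta,t_*]$ be the first time with $g(T)=\delta T$. Then $g(t)\geq\delta t$ on $[0,T]$, and \eqref{geq} gives
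\[
2\int_t^T\Lambda(w)\leq\log\frac{g(T)}{g(t)}\leq\log\frac Tt .
\]
Again by \eqref{geq}, the measure
\[
\mu=\int_0^T\Big[\big(\Lambda(w)+T^{-1}\big)\tr R+\beta(w)\cdot w\;\Haus|_{\partial\Omega}\Big]dt
\]
on $\overline\Omega$ has mass at most $2\sqrt\delta\,T$. By Vitali's covering lemma, the centres of balls of some radius $r$ and of $\mu$-measure greater than $\delta^{1/4}Tr^{d-1}$ form a set of content at most $C\delta^{1/4}$. Choose $x_n\in J^n$ outside this set, and rescale:
\[
W(x,s)=w(x_n+Tx,Ts),\qquad\Omega'=(\Omega-x_n)/T,\qquad\lambda(s)=\Lambda(W(s)).
\]
We rescale $R$ like a density and $\mu$ with the factor $T^{-d}$, and keep their names. Then \eqref{weq} holds for $W$ on $\Omega'\times(0,1)$, except that the summands of the $H^k$ product acquire positive weights depending on $T$. The measure $\mu$ is given by the same formula with $W$ in place of $w$ and $1$ in place of $T$. We have
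\begin{equation}\label{scaled}
2\int_s^1\lambda\leq\log\frac1s,\qquad\mu(\{|x|<r\})\leq\frac{r^{d-1}}n,\qquad r^{-d}\int_{B_r}|W(0)|^2\leq A
\end{equation}
for all $s\in(0,1)$ and $r>0$. From now on balls are intersected with $\Omega'$, and $B_r$ is centred at $0$.

Along a subsequence $W(0)$ converges in $L^2_{loc}(\Real^d)$ to a profile $V$ as in \eqref{jump}, with $v^+\neq v^-$. Since $V$ is divergence-free, $(v^+-v^-)\cdot\xi=0$. In the boundary case we can take $\xi=\lim\nu(x_n)$, and then $v^-=0$.

The index $n$ is mostly suppressed below, $o(1)$ refers to $n\to\infty$, and constants $C$ depend only on $\Omega$ and $A$. Put
\[
\theta=\frac d{d+2},\qquad m(s)=(1+\lambda(s))^\theta .
\]
By \eqref{scaled} and H\"older's inequality on dyadic intervals,
\begin{equation}\label{mint}
\int_0^1m\,ds\leq C\sum_{j\geq0}2^{-j(1-\theta)}(1+j)^\theta\leq C .
\end{equation}

\subsection{A local energy inequality}

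We use two standard estimates. Both are invariant under scaling, so their constants do not depend on $n$. First, by the inequalities of Korn and Morrey, for divergence-free $Z$, $x\in\overline{\Omega'}$ and $r\leq\diam\Omega'$,
\begin{equation}\label{korn}
\norm Z_{L^\infty(B_r(x))}+r^{1/2}[Z]_{C^{1/2}(B_r(x))}\leq C\big(r\Lambda(Z)+r^{-d/2}\norm Z_{L^2(B_{2r}(x))}\big).
\end{equation}
Second, let $\rho\leq\diam\Omega'$ and $\omega(x)=(1+|x|/\rho)^{-1}$. Let $f$ have mean zero and vanish outside $B_{2\rho}$. Then the solution of $\Delta q=f$, $\partial_\nu q=0$ in $\Omega'$ satisfies
\begin{gather}
\norm{\nabla^2q}_{L^2}\leq C\norm f_{L^2},\qquad|\nabla^2q|\leq C\rho^{-d}\norm f_{L^1}\omega^{d+1}\quad\text{outside }B_{4\rho},\label{neu1}\\
|\nabla q|\leq C\rho\norm f_{\infty}\omega^d,\qquad|\nabla^2q|\leq C\big(\norm f_\infty+\rho^{1/2}[f]_{C^{1/2}}\big)\omega^{d+1}.\label{neu2}
\end{gather}
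These follow from the $H^2$ and local Schauder estimates and from the bounds $|\nabla_x^i\nabla_y^j\mathcal N(x,y)|\leq C|x-y|^{2-d-i-j}$, $i\geq1$, for the Neumann function of a smooth domain \cite{sol}. The zero mean of $f$ gives the extra power of decay.

Let $\chi_r(x)=\chi_1(x/r)$, where $0\leq\chi_1\leq1$ is smooth, equals $1$ for $|x|\leq1$ and vanishes for $|x|\geq2$. For a radius $\rho_0\geq1$, to be fixed shortly, set
\[
M(s)=1+\sup_{r\geq\rho_0}r^{-d/2}\norm{W(s)}_{L^2(B_r)}.
\]
Controlling local energies on all large scales at once follows the practice for the Navier--Stokes equations, see for instance \cite{BKT}. Given a smooth divergence-free field $U(x,s)$ with $|U|\leq C$, we write
\[
z=W-U,\quad G=\partial_sU+U\cdot\nabla U,\quad Q_r=\int_{\Omega'}\chi_r|z|^2,\quad N_\rho=\sup_{r\geq\rho}\rho\,r^{-d-1}Q_r .
\]

\begin{lem}\label{l:local}
Let $\rho_0\leq\rho\leq\diam\Omega'$ and $\chi=\chi_\rho$. Suppose that $\chi U$ is tangent to $\partial\Omega'$, and let $\Delta q=z\cdot\nabla\chi$, $\partial_\nu q=0$. Then, on a time interval $I\subset[0,1]$ where $U$ is given,
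\begin{equation}\label{local}
\begin{aligned}
\dot Q_\rho\leq{}&2\min\{\lambda,\Lambda(U)\}Q_\rho-2\int\chi z\cdot G+C\rho^{d-1+\theta}mMN_\rho\\
&-2\int U\otimes U:\nabla^2q+\mathcal E_\rho,
\end{aligned}
\end{equation}
where
\[
\int_I|\mathcal E_\rho|\,ds\leq\frac Cn\,\rho^{d-1+\theta}\,\sup_IM\,\sup_I\big(1+\norm U_{C^k}\big).
\]
\end{lem}

\begin{proof}
Apply \eqref{korn} with $r=\rho(1+\rho\lambda)^{-2/(d+2)}$ to get
\begin{equation}\label{sup}
\norm W_{L^\infty(B_{4\rho})}\leq CM\rho^\theta m .
\end{equation}
The field $\phi=\chi z-\nabla q$ is the Leray projection of $\chi z$, and is an allowed test function in \eqref{weq}. We have $\frac12\dot Q_\rho=\langle\partial_sW,\phi\rangle-\int\chi z\cdot\partial_sU$. We go through the four terms of \eqref{weq}.

\emph{The nonlinear term.} Integration by parts gives the two identities
\begin{align*}
\int W\otimes W:\nabla(\chi z)+\int\chi z\cdot(U\cdot\nabla U)
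&=-\int\chi z\cdot S(W)z+\frac12\int|z|^2U\cdot\nabla\chi\\
&=-\int\chi z\cdot S(U)z+\frac12\int|z|^2W\cdot\nabla\chi .
\end{align*}
By \eqref{sup}, both are at most $\min\{\lambda,\Lambda(U)\}Q_\rho+C\rho^{d-1+\theta}mMN_\rho$.

It remains to bound $\int(W\otimes W-U\otimes U):\nabla^2q$, whose integrand is at most $C|z|(|W|+|U|)|\nabla^2q|$. For $f=z\cdot\nabla\chi$ we have $\norm f_{L^2}\leq C\rho^{d/2-1}N_\rho^{1/2}$ and $\norm f_{L^1}\leq C\rho^{d-1}N_\rho^{1/2}$. By \eqref{neu1} and \eqref{sup}, the ball $B_{4\rho}$ contributes at most $C\rho^{d-1+\theta}mMN_\rho$. By \eqref{neu1}, the shell $|x|\sim2^j\rho$, $j\geq2$, contributes at most
\[
C\rho^{-1}N_\rho^{1/2}\,2^{-j(d+1)}\cdot(2^j\rho)^d\,2^{j/2}N_\rho^{1/2}M=C2^{-j/2}\rho^{d-1}MN_\rho ,
\]
which is summable in $j$. The other three terms make up $\mathcal E_\rho$.

\emph{The stress.} By \eqref{korn} at radius $\rho$ and by \eqref{neu2},
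\[
|S(\phi)|\leq C\big(\lambda+M+\norm U_{C^1}\big)\omega^{d+1}.
\]
By \eqref{scaled}, $\int\omega^{d+1}d\mu\leq C\rho^{d-1}/n$. This gives the required bound for $\int_I\int\nabla\phi:dR\,ds$.

\emph{The friction.} By \eqref{neu2} and \eqref{sup}, $|\phi|\leq CM\rho^\theta m\,\omega^d$. Since $\int_{\partial\Omega'}\omega^d\leq C\rho^{d-1}$, $|\beta|\leq1$ and $\sqrt\delta\leq1/n$, the bound follows from \eqref{mint}.

\emph{The $H^k$ term.} For $|\alpha|\leq k$, the difference $\partial^\alpha\phi-\chi\partial^\alpha W$ is bounded in $L^2$ by $C'(\norm W_{H^{k-1}}+\norm U_{C^k})$. Here $C'$ depends only on $\Omega$ and on the lower bound $g_0/\delta$ for $T$. The part $\chi\partial^\alpha W$ contributes with a favourable sign. The rest contributes at most
\[
C'\epsilon\norm W_{H^k}\big(\norm W_{H^{k-1}}+\norm U_{C^k}\big).
\]
By \eqref{energy} and interpolation, its time integral is at most $C''\epsilon^{1/(2k)}(1+\sup_I\norm U_{C^k})$, with $C''$ depending only on $\Omega$, $E_0$ and $g_0/\delta$. We require $\epsilon$ to be so small that $C''\epsilon^{1/(2k)}\leq1/n$.
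\end{proof}

We first take $U=0$. Then $N_\rho\leq CM^2$, and \eqref{local}, \eqref{scaled} and \eqref{mint} give
\[
(M(s)-1)^2\leq2^dA+C\rho_0^{\theta-1}\sup_{[0,s]}M^3 .
\]
The function $M$ is continuous, $M(0)\leq1+\sqrt A$, and $\theta<1$. So we can fix $\rho_0$, depending only on $\Omega$ and $A$, such that
\begin{equation}\label{morrey}
M\leq C\quad\text{on }[0,1]\text{ for all large }n.
\end{equation}

We call $U=U_n$ a \emph{comparison flow} if $|U|\leq C$, if $\norm U_{C^k}$ is bounded uniformly in $n$ and $s$, and if the following holds locally uniformly in $\rho\geq\rho_0$: the field $\chi_\rho U$ is tangent for large $n$, and $\int U\otimes U:\nabla^2q\to0$ in $L^1(I)$. For a comparison flow, the second line of \eqref{local} is $o(1)$ in $L^1(I)$.

\begin{lem}\label{l:stab}
Let $\ell\in(0,1]$, and let $U$ be a comparison flow on $[0,\ell]$ with $\Lambda(U)\leq C/\ell$ and $G\to0$ uniformly. Then for all $\rho\geq\rho_1$, where $\rho_1$ depends only on $\Omega$ and $A$,
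\[
\limsup_{n\to\infty}\,\sup_{[0,\ell]}N_\rho\leq C\limsup_{n\to\infty}N_\rho(0).
\]
\end{lem}

\begin{proof}
Fix $L>1$. For $\rho\leq r\leq L\rho$ we have $N_r\leq(r/\rho)N_\rho$. So \eqref{local} at radius $r$, \eqref{mint} and Gr\"onwall's inequality give, for $s\leq\ell$,
\[
\rho\,r^{-d-1}Q_r(s)\leq CN_\rho(0)+C\rho^{\theta-1}\sup_{[0,\ell]}N_\rho+o(1).
\]
For $r\geq L\rho$ the left-hand side is at most $C/L$, by \eqref{morrey}. Take the supremum over $r$ and $s$, and absorb the second term on the right for $\rho\geq\rho_1$. Then let $n\to\infty$ and $L\to\infty$.
\end{proof}

\subsection{The boundary case}

Let $\mathsf d\in C^\infty(\overline\Omega)$ satisfy $\nabla\mathsf d=\nu$ on $\partial\Omega$, and put
\[
U(x)=\big(v^+\otimes\nu(x_n)-\nu(x_n)\otimes v^+\big)\nabla\mathsf d(x_n+Tx).
\]
The constant matrix is skew-symmetric, so $U$ is divergence-free and tangent to $\partial\Omega'$. Also $|\nabla U|\leq CT$ and $U\to v^+$ locally uniformly. By \eqref{neu2} and \eqref{sup},
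\[
\Big|\int U\otimes U:\nabla^2q\Big|=\Big|\int(U\cdot\nabla U)\cdot\nabla q\Big|\leq C_\rho\,m\,T\log(1/T).
\]
Thus $U$ is a comparison flow with $G\to0$. Since $W(0)\to V$, the last bound in \eqref{scaled} shows that $N_\rho(0)\to0$. By Lemma \ref{l:stab}, $\sup_s\norm{W-v^+}_{L^2(B_\rho)}\to0$ for every $\rho$.

Now \eqref{korn} and \eqref{scaled} give, for every $r\in(0,1)$,
\[
\int_{1/2}^1\norm{W-v^+}_{L^\infty(B_1)}\,ds\leq Cr+o(1).
\]
So this integral tends to zero. As $v^+\neq0$, the boundary part of $\mu$ gives $\liminf\mu(\{|x|<1\})>0$. This contradicts \eqref{scaled}.

\subsection{The interior case}

Write $V=b+a\operatorname{sign}(x\cdot\xi)$, where $a\neq0$ and $a\cdot\xi=0$. Fix a smooth, odd, non-decreasing function $F$ with $F=1$ on $[1,\infty)$, and consider the shear layers
\[
U_\ell(x,s)=b+aF\Big(\frac{(x-sb)\cdot\xi}\ell\Big),\qquad0<\ell\leq1 .
\]
For fixed $\ell$ they satisfy $G=0$ and $\Lambda(U_\ell)\leq C/\ell$. Since $F$ is constant in the direction $a$,
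\[
U_\ell\otimes U_\ell:\nabla^2q=b\cdot\nabla(b\cdot\nabla q)+a\cdot\nabla\big(2F\,b\cdot\nabla q+F^2a\cdot\nabla q\big).
\]
The boundary $\partial\Omega'$ has distance at least $1/(AT)$ from the origin and area $CT^{1-d}$. By \eqref{neu2} and \eqref{sup}, the integral of the last expression is therefore at most $C\int_{\partial\Omega'}|\nabla q|\leq C_\rho mT$ in modulus. So $U_\ell$ is a comparison flow. The same holds if $\ell$ depends smoothly on $s$ and stays away from zero.

For $U=U_\ell$ we have $\limsup N_\rho(0)\leq C\ell/\rho$. By Lemma \ref{l:stab} the same bound holds on all of $[0,\ell]$.

Now let $\kappa,s_0\in(0,1)$, let $\rho\geq\max\{\rho_1,2+2|b|\}$, and use the spreading layer $U=U_{\kappa s}$ on $[s_0,1]$. For $s\in[\ell/2,\ell]$ we have $\int\chi_r|U-U_\ell|^2\leq C\ell r^{d-1}$. Using finitely many dyadic values of $\ell$, we conclude that for large $n$
\begin{equation}\label{linear}
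y(s):=\rho^{1-d}Q_\rho(s)\leq\rho N_\rho(s)\leq C_1s\qquad\text{on }[s_0,1],
\end{equation}
where $C_1$ is independent of $\kappa$, $s_0$ and $\rho$.

The spreading layer loses energy, and this produces a negative term in \eqref{local}. Put
\[
\eta=\frac{(x-sb)\cdot\xi}{\kappa s},\qquad\Psi(\eta)=\int_\eta^\infty\sigma F'(\sigma)\,d\sigma .
\]
The function $\Psi$ is non-negative and supported in $[-1,1]$, and $\int\Psi F'\,d\eta>0$. We compute
\[
G=-s^{-1}\eta F'(\eta)\,a=\kappa\,a\,\partial_\xi\big(\Psi(\eta)\big).
\]
Since $\xi\cdot U$ is constant,
\[
\partial_\xi(a\cdot z)=2a\cdot S(W)\xi-a\cdot\nabla(\xi\cdot z)-\frac{|a|^2}{\kappa s}F'(\eta).
\]
Integrating by parts, first in the direction $\xi$ and then in the direction $a$, we obtain
\begin{align*}
-2\int\chi z\cdot G={}&4\kappa\int\chi\Psi\,a\cdot S(W)\xi-\frac{2|a|^2}s\int\chi\Psi F'\\
&+2\kappa\int\Psi\big[(a\cdot z)\,\partial_\xi\chi+(\xi\cdot z)\,a\cdot\nabla\chi\big].
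\end{align*}
All three integrands are supported in a slab of width $2\kappa s$. The first term is at most $2C_2\kappa^2s\lambda\rho^{d-1}$. The second is at most $-c_1\kappa\rho^{d-1}$. Here $C_2,c_1>0$ are independent of $\kappa$, $s_0$ and $\rho$. The third term is at most $C\rho^{d-2}$, by the Cauchy--Schwarz inequality and \eqref{linear}. Hence \eqref{local} becomes
\[
\dot y\leq2\lambda\,(y+C_2\kappa^2s)-c_1\kappa+C\rho^{\theta-1}m+o(1),
\]
where the last term tends to zero in $L^1(s_0,1)$.

Fix $\kappa$ with $C_2\kappa\leq c_1/2$, and set $Y=y+c_1\kappa s$. By \eqref{linear}, $Y\leq(C_1+c_1)s$. Therefore
\[
y+C_2\kappa^2s\leq Y-\tfrac12c_1\kappa s\leq(1-\gamma)Y,\qquad\gamma:=\frac{c_1\kappa}{2(C_1+c_1)}\in(0,1),
\]
and so
\[
\dot Y\leq2(1-\gamma)\lambda Y+C\rho^{\theta-1}m+o(1).
\]
Gr\"onwall's inequality, \eqref{scaled} and \eqref{mint} now give
\[
c_1\kappa\leq Y(1)\leq s_0^{\gamma-1}\big((C_1+c_1)s_0+C\rho^{\theta-1}+o(1)\big).
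\]
Let $n\to\infty$ and then $\rho\to\infty$. We obtain $c_1\kappa\leq(C_1+c_1)s_0^\gamma$ for every $s_0\in(0,1)$, which is impossible. This proves Proposition \ref{p:growth}, and with it Theorem \ref{t:jump}.\qed

\begin{rem}
Theorems \ref{t:jump} and \ref{t:exist} also hold on $\mathbb T^d$, with the following changes. After a Galilean transformation, let $H$ and $\V$ consist of fields of mean zero. In Section \ref{s:sub}, replace \eqref{hardy} by $\norm\phi\leq C\Lambda(\phi)$, let $J_j$ be a mollification, and obtain $\Sigma$ from the usual symmetric antidivergence of order $-1$. In the present section, omit the friction, let $\Omega'$ be the rescaled period cell centred at $x_n$, and let $q$ be periodic. Lemma \ref{l:local} is then used only for $\rho\leq1/(8T)$, since larger radii in \eqref{morrey} are controlled by \eqref{energy}. Only the interior case occurs, with the faces of the cell in the role of $\partial\Omega'$.
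\end{rem}

\section{A Criterion for Weak-Strong Uniqueness}

\begin{proof}[Proof of Corollary \ref{c:ws}]
Suppose first that $U$ does not vanish identically on $\partial\Omega\times[0,T]$. Then for some $t_0<T$ the field $U(t_0)$ is non-zero on an open subset of $\partial\Omega$. All points of that subset are jump points, so $U(t_0)$ is wild by Theorem \ref{t:jump}. Since $U$ conserves energy, following $U$ up to time $t_0$ and then any admissible solution starting from $U(t_0)$ gives an admissible solution on $(0,T)$. There are infinitely many of these. Those different from $U$ are not dissipative, because dissipative solutions coincide with a $C^1$ solution with the same data \cite[Proposition 4.1]{lions}; see \cite[Section 6]{BSW} for the formulation in bounded domains.

The converse is the usual relative energy argument. Suppose that $U=0$ on $\partial\Omega\times[0,T]$, and let $v$ be admissible with $v(0)=U(0)$. The extension of $U$ by zero is Lipschitz. By Lemma \ref{l:approx}, the fields $J_jU$ have uniformly bounded symmetric gradients, and they converge to $U$ in $L^2$ together with their first derivatives in space and time. Testing with $J_jU$ and passing to the limit gives
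\[
\frac d{dt}(v,U)=(v,\partial_tU)+\int_\Omega v\otimes v:\nabla U\,dx=\int_\Omega(v-U)\cdot S(U)(v-U)\,dx .
\]
The second equality uses the equation for $U$ and the fact that $v,U\in H$. Since $\norm{v(t)}^2\leq E_0=\norm{U(t)}^2$, it follows that
\[
\norm{v(t)-U(t)}^2\leq2E_0-2(v(t),U(t))\leq2\int_0^t\Lambda(U)\norm{v-U}^2ds,
\]
and $v=U$ by Gr\"onwall's inequality.
\end{proof}

\begin{rem}
Both alternatives occur. In the plane, a smooth radial vortex with compact support in $\Omega$ is stationary and vanishes on the wall, so it has $T_*=\infty$. By Theorem \ref{t:generic} it is nevertheless a limit of wild data in $\V$. In particular, wild data may be smooth and identically zero near the boundary.
\end{rem}

\end{document}
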